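\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\lql}{\overline{\Q}_\ell}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\spin}{\mathrm{spin}}\newcommand{\std}{\mathrm{std}}
\newcommand{\simil}{\mathrm{sim}}\newcommand{\WD}{\mathrm{WD}}
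\newcommand{\sss}{\mathrm{ss}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Strictly compatible systems for general symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\GSp_{2n}$ over a totally real field. We show that $\pi$ has $\GSpin_{2n+1}$-valued $\ell$-adic Galois representations whose semisimplified Weil--Deligne representations at every finite place $v$ are independent of $\ell$, the case $v|\ell$ included. If the Arthur parameter is generic, this holds with monodromy. We identify the local representations whenever $\pi_v$ is in the principal series. In particular they are unramified or crystalline wherever $\pi$ is unramified. There is no hypothesis on $\pi$ at a finite place, and no prime is excluded. As an application we obtain the functional equation of the spin $L$-function for generic parameters of spin-regular weight.
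\end{abstract}

\tableofcontents

\section*{Introduction}

Buzzard and Gee \cite[Conj.~3.2.2]{BG} predict that an $L$-algebraic automorphic representation of a split reductive group has $\ell$-adic Galois representations with values in the dual group. These should match the Satake parameters at all unramified places prime to $\ell$, and should be crystalline at the unramified places above $\ell$. One expects more: at each finite place the Weil--Deligne representation should not depend on $\ell$, even if $\ell$ is the residue characteristic.

Let $F$ be a totally real field and $n\ge2$. The dual group of $\GSp_{2n}$ is $H=\GSpin_{2n+1}$. It has the representations $\spin$ and $\std$, of dimensions $2^n$ and $2n+1$, and the spinor norm $\cN$. Let $\pi$ be a cuspidal automorphic representation of $\GSp_{2n}(\A_F)$, cohomological for an irreducible algebraic representation $\xi=\otimes_{y|\infty}\xi_y$, with central character $\omega_\pi$. Then $\pi^L:=\pi|\simil|^{n(n+1)/4}$ is $L$-algebraic. Let $\mu_y$ be the negative of the infinitesimal character of $\pi^L_y$, viewed as a conjugacy class of cocharacters of $H$.

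We say that $\pi_v$ is \emph{in the principal series} if $\pi^L_v$ is a subquotient of the normalized induction of a character, possibly ramified, of a Borel subgroup. Class field theory turns this character into a parameter $\phi_{\pi_v}\colon W_{F_v}\to H(\C)$. Two conditions will be referred to.
\begin{itemize}
\item[\textbf{(St)}] At some finite place, $\pi$ is a character twist of the Steinberg representation.
\item[\textbf{(gen)}] The Arthur parameter of the restriction of $\pi$ to $\mathrm{Sp}_{2n}$ is generic, that is, trivial on Arthur's $\mathrm{SL}_2$.
\end{itemize}
The first implies the second \cite[Cor.~2.2]{KS}. Neither is assumed unless stated.

\begin{thmx}[Theorem \ref{thm:final}]\label{thm:A}
For every prime $\ell$ and every $\iota\colon\C\simeq\lql$ there is a semisimple representation
$$\rho_{\pi,\iota}\colon\mathrm{Gal}(\overline F/F)\to\GSpin_{2n+1}(\lql),$$
unique up to local conjugacy, with the following properties. In (iii)--(v), $v$ is any finite place, possibly dividing $\ell$, and $r$ is any algebraic representation of $H$.
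\begin{enumerate}
\item[(i)] $\std\circ\rho_{\pi,\iota}$ is the representation attached to the Arthur parameter, $\cN\circ\rho_{\pi,\iota}$ corresponds to $\omega_\pi|\cdot|^{n(n+1)/2}$, and $\rho_{\pi,\iota}$ is odd at every real place.
\item[(ii)] $\rho_{\pi,\iota}$ is de Rham above $\ell$, with Hodge--Tate cocharacter $\mu_y$ at the embedding $\iota y$.
\item[(iii)] The semisimplification of $\iota^{-1}\WD_v(r\circ\rho_{\pi,\iota})$ is independent of $\ell$ and $\iota$. Under (gen), so is its Frobenius semisimplification, monodromy included.
\item[(iv)] If $\pi_v$ is in the principal series, the semisimplification in (iii) is $r\circ\phi_{\pi_v}$.
\item[(v)] If $\pi_v$ is unramified, then $\rho_{\pi,\iota}$ is unramified ($v\nmid\ell$) or crystalline ($v|\ell$) at $v$. If $\pi_v$ is Iwahori-spherical, then $\rho_{\pi,\iota}$ is semistable at $v$, and under (gen) the Frobenius semisimplification of $\iota^{-1}\WD_v(\rho_{\pi,\iota})$ is conjugate in $H$ to the Kazhdan--Lusztig parameter of $\pi_v^L$.
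\end{enumerate}
\end{thmx}

The closest earlier result, on which the proof builds, is the main theorem of Kret and Shin \cite{KS}. Under (St) they construct $\rho_{\pi,\iota}$ and prove (i) and (ii). Call a prime bad if it is $2$, ramifies in $F$, or lies below a ramified place of $\pi$. They prove (iv) when $v$ divides neither $\ell$ nor a bad prime, and crystallinity when $\ell$ is not bad. In the other cases they obtain crystallinity or semistability up to an undetermined quadratic twist. Thus (iii)--(v) strengthen their theorem even under (St).

Ta\"ibi \cite{Ta25} constructed $\rho_{\pi,\iota}$ for Siegel eigenforms of level one over $\Q$, and proved that it is crystalline at $\ell$ and has the right Frobenius classes away from $\ell$. Daniels, van Hoften, Kim and Zhang \cite{DHKZ} relate the cohomology of Shimura varieties at $v\nmid\ell$ to Fargues--Scholze parameters; their theorem is our geometric input at bad primes. For $n=2$ local-global compatibility is available through the transfer to $\GL_4$, see \cite{Mok}.

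\begin{thmx}[Corollary \ref{cor:L}]\label{thm:B}
Assume (gen), and that $\spin\circ\mu_y$ has distinct weights for every $y$. Then the spin $L$-function of $\pi^L$, completed with the local factors given by Theorem \ref{thm:A}, is meromorphic on $\C$ and satisfies
$\Lambda(s,\pi^L,\spin)=\epsilon(s,\pi^L,\spin)\Lambda(1-s,\pi^L,\spin^\vee)$.
\end{thmx}

Under (St), meromorphic continuation in this weight range is proved in \cite[\S13]{KS}.

Theorem \ref{thm:A} falls short of the full conjecture in two ways. Frobenius is not shown to act semisimply; this is open already for elliptic modular forms. When $\pi_v$ is not in the principal series, the representation in (iii) is not described in terms of $\pi_v$ alone. As in \cite{KS}, Arthur's classification is used, and with it the twisted weighted fundamental lemma on which it rests.

\medskip\noindent\textbf{Idea of proof.} The representations $\std$ and $\cN$ determine a semisimple class in $H$ up to sign. At each place the problem is to find this sign.

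\smallskip\noindent\textbf{Step 1}: Steinberg forms of very regular weight. Here potential automorphy gives independence of $\ell$, and \cite{DHKZ} gives the sign provided that no two spin eigenvalues add up to zero (\S\ref{s:St}).

\smallskip\noindent\textbf{Step 2}: Definite groups, $v|\ell$. We deform twice. A finite slope family at $v$ makes the weight at $v$ very regular, which separates the spin eigenvalues by their valuations. A second family, with fixed weight at $v$, reaches forms that are Steinberg at another place above $\ell$ (\S\ref{s:dense}, \S\ref{s:def}). Independence of $\ell$ then removes the proviso from Step 1. So the case $v\nmid\ell$ is deduced from the case $v|\ell$.

\smallskip\noindent\textbf{Step 3}: The split group. For an auxiliary prime $\ell$, we approximate $\pi$ by forms on a definite group (\S\ref{s:aux}). The resulting Galois representation lets us construct base changes of $\pi$ to definite groups, to which Step 2 applies for every $\ell$ (\S\ref{s:bc}).

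\smallskip
Several ideas are borrowed. Improving regularity on an eigenvariety follows Chenevier--Harris \cite{CH}, and base change to definite groups follows Ta\"ibi \cite{Ta16}. Section \ref{s:dense} is an analogue of the density theorems for supercuspidal forms of Emerton--Pa\v sk\=unas \cite{EP} and Fintzen--Shin \cite{FiS}. Section \ref{s:aux} combines a theorem of Scholze \cite{Sch} with Serre's evaluation of modular forms at supersingular points, in the $\ell$-adic form due to Howe \cite{How}.

\section*{Notation}
\begin{itemize}
\item $\Gamma_E$ is the absolute Galois group of a field $E$, and $I_v\subset W_v$ are the inertia and Weil groups at $v$. Frobenius elements are geometric, have degree $1$, and correspond to uniformizers. The cyclotomic character has Hodge--Tate weight $-1$.
\item We usually suppress $\iota$. The field $L\subset\lql$ is finite over $\Q_\ell$ and is enlarged when needed. It has integers $\cO$ and residue field $k$. The $\ell$-adic character attached to an algebraic Hecke character $\omega$ is $\hat\omega$.
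\item Galois representations are continuous. Two $H$-valued ones are \emph{locally conjugate}, written $\rho\approx\rho'$, if $f\circ\rho=f\circ\rho'$ for all class functions $f\in\cO[H]^H$. By \cite[Lem.~1.1]{KS}, semisimple classes in $H$ are determined by their images under $\spin$, $\std$ and $\cN$.
\item The \emph{component field} of a representation is the extension cut out by the component group of the Zariski closure of its image. Restriction to an extension linearly disjoint from it does not change that closure.
\item $\rho^W_v\colon W_v\to H(\lql)$ is the Weil group part of $\WD_v(\rho)$. For $\pi_v$ in the principal series, $\rho$ is \emph{compatible with $\pi$ at $v$} if $\rho^W_v(\sigma)_\sss$ is conjugate to $\phi_{\pi_v}(\sigma)$ for all $\sigma\in W_v$. It suffices to check $\sigma$ of positive degree, as these determine the trace of a representation of $W_v$. For $v\nmid\ell$ one may replace $\rho^W_v$ by $\rho$.
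\item For $\sigma\in W_v$ and $f\in\cO[H]^H$, let $z_{\sigma,f}$ be the element of the Bernstein center of $\GSp_{2n}(F_v)$ that acts on $\pi_v$ by $f(\phi_{\pi_v}(\sigma))$ if $\pi_v$ is in the principal series, and by $0$ otherwise. At a fixed level it is a Hecke operator with coefficients in $L$. At hyperspecial level, for $v\nmid\ell$ and $\deg\sigma=1$, it is integral and is written $T_{v,f}$.
\item An inner form $I$ of $\GSp_{2n}$ is \emph{definite} if it is compact modulo center at all real places and split at all finite places prime to $\ell$.
\end{itemize}

\section{Recollections}

Let $\pi$ be a cohomological cuspidal representation of $\GSp_{2n}(\A_F)$, or of a definite inner form that is split at all finite places. An automorphic constituent of its restriction to the derived group \cite{LS} has an Arthur parameter $\psi=\boxplus_i\tau_i[d_i]$, by \cite[Thm.~1.5.2]{Art} and \cite{Ta19}. The $\tau_i$ are self-dual cuspidal representations of general linear groups, regular algebraic up to twist. Condition (gen) says that all $d_i=1$.

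\begin{itemize}
\item[(A1)] A regular algebraic, essentially self-dual cuspidal representation of $\GL_m(\A_F)$ has de Rham Galois representations with the expected weights. At every finite place, including those above $\ell$, their Frobenius-semisimple Weil--Deligne representations are pure and given by the local Langlands correspondence \cite[Thm.~2.1.1]{BLGGT}, \cite{Car}. So $\psi$ gives a semisimple $R_\pi\colon\Gamma_F\to\GL_{2n+1}(\lql)$ with Hodge--Tate cocharacters $\std\circ\mu_y$.
\item[(A2)] If $\pi_v$ is unramified, so is $\psi_v$ \cite{Moe}. Under (gen), if $\pi_v$ is in the principal series then $\WD_v(R_\pi)^\sss\simeq\std\circ\phi_{\pi_v}$, because Arthur's correspondence respects cuspidal supports \cite{Mou}.
\item[(A3)] The packet of a local Arthur parameter that is trivial on inertia contains an Iwahori-spherical member with trivial character. It is the member with trivial character of the associated $L$-packet \cite[Prop.~7.4.1]{Art}, whose cuspidal support is given by M{\oe}glin's description, see \cite{Mou}.
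\end{itemize}

\begin{lemma}\label{lem:dR}
If $\rho\colon\Gamma_F\to H(\lql)$ satisfies $\std\circ\rho\simeq R_\pi$ and $\cN\circ\rho$ corresponds to $\omega_\pi|\cdot|^{n(n+1)/2}$, then $\rho$ is de Rham with Hodge--Tate cocharacters $\mu_y$.
\end{lemma}
\begin{proof}
The image of $\rho$ under the isogeny $H\to\SO_{2n+1}\times\Gm$ is de Rham, and its Hodge--Tate cocharacters lift to the $\mu_y$. By Wintenberger's theorem (see \cite[\S6]{Con}) it therefore has a semistable lift on an open subgroup of $\Gamma_{F_v}$, for each $v|\ell$. Two lifts agree on a smaller open subgroup.
\end{proof}

Call $\xi_y$ \emph{very regular} if its highest weight is regular and $\spin\circ\mu_y$ has distinct weights. This excludes finitely many affine hyperplanes. A \emph{Steinberg form} is a cuspidal representation of $\GSp_{2n}(\A_F)$ satisfying (St), cohomological with all $\xi_y$ very regular. For such $\pi$ the following is proved in \cite{KS}, where our $\rho_\pi$ is written $\rho^C_\pi$.

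\begin{itemize}
\item[(K1)] There is a representation $\rho_\pi$ satisfying Theorem \ref{thm:A}(i),(ii), unramified and compatible with $\pi$ away from $\ell$ and the bad primes (\S\S9--10). Oddness amounts to $\Tr\std\rho_\pi(c)=(-1)^n$ for complex conjugations $c$.
\item[(K2)] Let $F\ne\Q$, with the Steinberg twist unramified. There is an inner form $G$, split at the other finite places, with compact Shimura varieties of abelian type over $F$. For a transfer $\pi^\natural$ of $\pi$ to $G$, the $\pi^{\natural,\infty}$-part of their cohomology with coefficients in $\xi$ has semisimplification a positive multiple of $\spin^\vee\circ\rho_\pi$ (\S\S7--9).
\item[(K3)] $\spin\circ\rho_\pi$ is irreducible on every open subgroup. It becomes automorphic, as in (A1), over a totally real Galois extension of $F$ (\S3 and \S13).
\end{itemize}

We also use the weak compatibility theorem of \cite{DHKZ} for compact Shimura varieties of abelian type (see \S1.4 there).
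\begin{itemize}
\item[(Ig)] Let $d$ be the dimension, $\Pi$ an automorphic representation, and $v$ a place of the reflex field above any prime $p\neq\ell$. Assume that $\ell$ is prime to the order of the component group of the center. Every irreducible $W_v$-subquotient of the $\Pi^\infty$-part of the cohomology of an automorphic local system occurs in $(r_{-\mu}\circ\phi^{\rm FS}_{\Pi_p})|\cdot|^{-d/2}$.
\end{itemize}
Here $\phi^{\rm FS}$ is the Fargues--Scholze parameter, and duals are normalized as in Kottwitz's formula at good places.

\begin{lemma}\label{lem:transfer}
Let $P_0$ be a nonempty finite set of finite places, and $G$ an inner form of $\GSp_{2n}$ split at the finite places outside $P_0$. Let $\pi$ be a cuspidal representation of $G(\A_F)$ of very regular weight, Steinberg up to twist at all places of $P_0$.
\begin{enumerate}
\item On any other such inner form there is a $\pi'$ of the same kind and weight, with $\pi'_v\simeq\pi_v$ for all finite $v\notin P_0$.
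\item Let $G=\GSp_{2n}$, and let $F'/F$ be totally real, quadratic and split at some $v\notin P_0$. There is a Steinberg form $\pi'$ over $F'$ which is the base change of $\pi$ almost everywhere, with $\pi'_w\simeq\pi_v$ for $w|v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Twist by a character of finite order to make the Steinberg twists unramified. Then follow the proofs of \cite[Prop.~6.3(1), Prop.~6.6]{KS} with two changes. Put a Lefschetz function at every place of $P_0$. Leave the test function arbitrary at the places where components are to be matched, and use linear independence of characters there too. At these places a function is its own transfer in (1), and $f\otimes f'$ transfers to $f*f'$ in (2). The surviving terms on the side of $\pi$ still all have the same sign, so the other side is nonzero.
\end{proof}

\section{Limits and descent of $\GSpin$-valued representations}

Let $E$ be a number field and $\mathcal V$ a density one set of places prime to $\ell$. Let $\T$ be a commutative $\cO$-algebra with homomorphisms $\cO[H]^H\to\T$, $f\mapsto T_{w,f}$, for $w\in\mathcal V$. An \emph{eigensystem} is a homomorphism $x\colon\T\to\overline\Z_\ell$ with image finite over $\cO$. A representation $\rho\colon\Gamma_E\to H(\lql)$ is \emph{attached} to $x$ if $f(\rho(\sigma))=x(T_{w,f})$ for all $f$, all $w\in\mathcal V$ and all $\sigma\in W_w$ of degree $1$.

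For a set $\cX$ of eigensystems let $\T_\cX$ be the closure of the image of $\T$ in $\prod_{x'\in\cX}x'(\T)$, a profinite ring. We call $x$ a \emph{limit} of $\cX$ if it extends continuously to $\T_\cX$. Enlarging $L$, we assume that $x$ is $\cO$-valued.

\begin{lemma}\label{lem:shrink}
A limit $x$ of $\cX$ is a limit of those $x'\in\cX$ that are congruent to $x$ modulo the maximal ideal. If $x(t)\neq0$, it is also a limit of those with $x'(t)\neq0$.
\end{lemma}
\begin{proof}
The ring $\T_\cX$ is a product of local rings and $x$ factors through one of them. This gives the first claim. If a net $t_\alpha$ tends to $0$ at all $x'$ with $x'(t)\ne0$, then $tt_\alpha$ tends to $0$ in $\T_\cX$. Hence $x(t_\alpha)\to0$.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $x$ be a limit of $\cX$, and suppose that each $x'\in\cX$ has an attached $\rho_{x'}$. Then $x$ has an attached semisimple $\rho_x$. For $f\in\cO[H]^H$ and $\gamma\in\Gamma_E$, some element $f_\gamma\in\T_\cX$ takes the value $f(\rho_{x'}(\gamma))$ at every $x'\in\cX\cup\{x\}$.
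\end{proposition}
\begin{proof}
The tuple $f_\gamma=(f(\rho_{x'}(\gamma)))_{x'\in\cX}$ is continuous in $\gamma$, so it lies in $\T_\cX$ by Chebotarev's theorem. For $r=\spin,\std,\cN$, the pseudocharacter $\gamma\mapsto x((\Tr r)_\gamma)$ is the trace of a semisimple representation $R_r$. The image of $R=\oplus_rR_r$ is a compact $\ell$-adic Lie group. So it is topologically generated by finitely many elements $R(\gamma_1),\dots,R(\gamma_m)$.

Let $A\subset L[H^m]^H$ be generated by the functions $f(u(h_1,\dots,h_m))$, where $u$ runs over the free group. Sending such a function to $f_{u(\gamma_1,\dots,\gamma_m)}$ defines a homomorphism $A\to\T_\cX[1/\ell]$, since relations can be checked at each $x'$. Thus $x$ gives a point of $\operatorname{Spec}A$.

The algebra $L[H^m]^H$ is finite over the subalgebra generated by traces of words in a faithful representation \cite{Vin}, hence over $A$. So our point comes from a tuple $(h_i)\in H^m(\lql)$ with closed orbit. For each $r$, the representations of the free group given by the $r(h_i)$ and by the $R_r(\gamma_i)$ are semisimple with equal traces. We may therefore assume $R_r(\gamma_i)=r(h_i)$. Then $R$ takes values in the closed subgroup $H$, which defines $\rho_x$.

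Finally, $f\mapsto x(f_\gamma)$ defines a semisimple class of $H$. Its powers have the same traces as those of $\rho_x(\gamma)$ in the three representations $r$. So it is the class of $\rho_x(\gamma)_\sss$.
\end{proof}

The next result is in the spirit of the semistable pseudodeformation rings of \cite{WE,AHTW}. We give a direct proof.

\begin{proposition}\label{prop:st}
In the situation of Proposition \ref{prop:limit}, let $K$ be a finite extension of $E_v$ with $v|\ell$. Let $r$ be a representation of $H$, $\sigma\in W_K$ and $z\in\T[1/\ell]$. Suppose that for all $x'\in\cX$ the representation $V_{x'}=r\circ\rho_{x'}|_{\Gamma_K}$ is semistable with Hodge--Tate weights in a fixed interval $[a,b]$, and that $\Tr(\sigma|\WD(V_{x'}))=x'(z)$. Then the same holds at $x$ for the semisimplification of $r\circ\rho_x|_{\Gamma_K}$.
\end{proposition}
\begin{proof}
We may assume $\T_\cX$ local. Let $A_0$ be its closed subalgebra generated by the coefficients of the characteristic polynomials of $\Gamma_K$ and by an integral multiple $\ell^jz$. It is Noetherian, because pseudodeformation rings of $\Gamma_K$ are \cite{Che}. The set $\cX$ is Zariski dense in $\operatorname{Spec}A_0[1/\ell]$. Each closed point $y$ of this scheme gives a semisimple representation $V_y$ of $\Gamma_K$.

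We claim that $V_y$ is semistable with weights in $[a,b]$. If $\alpha\in\cO[[\Gamma_K]]$ kills all $V_{x'}$, then $\Tr(\alpha\gamma)=0$ in $A_0$ for all $\gamma$, so $\alpha$ kills $V_y$. Let $B_y$ be the image of $\cO[[\Gamma_K]]$ in $\mathrm{End}(V_y)$. By compactness, each $B_y/\ell^m$ is a quotient of the image of $\cO[[\Gamma_K]]$ in a finite product of the $\mathrm{End}(V_{x'})$. Under left multiplication that image is a lattice in a semistable representation with weights in $[a,b]$. Liu's theorem \cite{Liu} says that $B_y[1/\ell]$ is then semistable with weights in $[a,b]$. The claim follows.

Let $A$ be the normalization of an irreducible component of $A_0$ through $x$, and $X$ the rigid generic fiber of $A$. Consider the function $t(y)=\Tr(\sigma|\WD(V_y))$ on $X$. Over a connected affinoid of $X$ there is a reduced proper surjective cover on which the pseudocharacter is the trace of a locally free family, semisimple on a dense Zariski open subset \cite[Lem.~7.8.11]{BC}. By \cite[Thms.~B, C]{BeC}, $D_{\rm st}$ of this family is a vector bundle compatible with specialization. So $t$ is analytic on the cover. It is constant on fibers and $X$ is normal, so $t$ is analytic on $X$.

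The Frobenius slopes lie in $[a,b]$, so $t$ is bounded. Bounded analytic functions on $X$ belong to $A[1/\ell]$ by \cite[Thm.~7.4.1]{dJ}. Since $t=z$ on a Zariski dense subset of $\operatorname{Spec}A[1/\ell]$, we get $t=z$.
\end{proof}

The following variant of the usual patching argument allows for the failure of local conjugacy to imply conjugacy in $H$.

\begin{proposition}\label{prop:descent}
Let $c_v$ be semisimple classes in $H(\lql)$, given for almost all $v$. Let $R\colon\Gamma_F\to\GL_{2n+1}(\lql)$ be semisimple, with Frobenius classes $\std(c_v)$. Let $\mathcal F$ be a set of finite extensions $F'/F$, each with a semisimple $\rho_{F'}\colon\Gamma_{F'}\to H(\lql)$ whose Frobenius class is $c_v$ at almost all places $w|v$ of degree one. Suppose that every finite extension of $F$ is linearly disjoint from some Galois member of $\mathcal F$. Then there is a semisimple $\rho\colon\Gamma_F\to H(\lql)$ with $\rho|_{\Gamma_{F'}}\approx\rho_{F'}$ for all $F'\in\mathcal F$.
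\end{proposition}
\begin{proof}
Let $M$ be the component field of $R$. Restricting to a member of $\mathcal F$ disjoint from $M$, we see that $R$ may be taken to have values in $\SO_{2n+1}$. By Tate's theorem it has a lift $\tilde\rho$ to $H$. By \cite[Prop.~B.1]{KS}, after conjugation $\rho_{F'}=\tilde\rho\otimes\chi_{F'}$ for a character $\chi_{F'}$ of $\Gamma_{F'}$.

For $K/F$ finite let $Y(K)$ be the group of characters $\chi$ of $\Gamma_K$ with $\tilde\rho\otimes\chi\approx\tilde\rho$ on $\Gamma_K$. Such a $\chi$ is quadratic, and $\Tr\spin\tilde\rho$ vanishes where $\chi=-1$. This vanishing is a Zariski closed condition on $\SO_{2n+1}$ that fails at $1$. So $\chi$ is trivial on $\Gamma_{KM}$. If $K$ is disjoint from $M$, Zariski density now shows that restriction $Y(F)\to Y(K)$ is bijective. We are free to multiply any $\chi_{F'}$ by an element of $Y(F)$.

Choose Galois $F_1,F_2\in\mathcal F$ with $M,F_1,F_2$ jointly linearly disjoint, and write $\chi_i=\chi_{F_i}$. Since $\chi_1/\chi_2\in Y(F_1F_2)$, we may assume $\chi_1=\chi_2$ on $\Gamma_{F_1F_2}$. For $\gamma\in\Gamma_{F_2}$ the character $\chi_1^\gamma/\chi_1$ lies in $Y(F_1)$ and is trivial on $\Gamma_{F_1F_2}$, so it is trivial. Hence $\chi(\gamma_1\gamma_2)=\chi_1(\gamma_1)\chi_2(\gamma_2)$ defines a character of $\Gamma_F=\Gamma_{F_1}\Gamma_{F_2}$. Put $\rho=\tilde\rho\otimes\chi$.

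Let $F_3\in\mathcal F$ be disjoint from $MF_1F_2$. We may assume that $\chi_{F_3}/\chi$ is trivial on $\Gamma_{F_1F_3}$. Its restriction to $\Gamma_{F_2F_3}$ lies in $Y(F_2F_3)$ and is trivial on $\Gamma_{F_1F_2F_3}$, so it is trivial too. Thus $\rho|_{\Gamma_{F_3}}\approx\rho_{F_3}$.

For arbitrary $F'\in\mathcal F$, take such an $F_3$ that is also disjoint from the component field of $(\rho|_{\Gamma_{F'}},\rho_{F'})$. These two representations are locally conjugate on $\Gamma_{F'F_3}$, hence on $\Gamma_{F'}$ by Zariski density.
\end{proof}

\section{Approximation by Steinberg forms}\label{s:dense}

Let $I$ be definite, with center $Z$. Let $\omega$ be a Hecke character with $\omega_y(z)=z^{-\kappa}$ at all real places, where $\kappa\in\Z$. Let $P_0\subset P$ be nonempty sets of places above $\ell$ such that
\begin{equation}\label{eq:par}
\text{$I$ is split at the finite places outside $P_0$, and $\omega_v(-1)=1$ for $v\in P_0$.}
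\end{equation}
Fix a level $K^P\subset I(\A_F^{\infty,P})$. Fix an irreducible weight $\xi^P$, with central character $z^\kappa$, at the embeddings that do not induce a place of $P$. Let $\Pi$ be the Banach space of continuous functions $\varphi\colon I(F)\backslash I(\A_F^\infty)\to\xi^P(L)$ with
$$\varphi(gzu)=\hat\omega(z)\,u_\ell^{-1}\varphi(g)\qquad(z\in Z(\A_F^\infty),\ u\in K^P).$$
The group $I(F_P)$ acts by translation. Let $W$ be a weight at the embeddings above $P$, with central character $z^\kappa$. The smooth vectors of $\Pi\otimes W$ are the automorphic forms of weight $W\otimes\xi^P$, level $K^P$ and central character $\omega$.

Let $\T$ be any $\cO$-algebra of operators from the Bernstein centers at places outside $P$ that preserves the unit ball $\Pi^\circ$. Let $\cX_{\rm St}$ be the set of eigensystems of those automorphic representations, as above, that have very regular weight above $P$ and are Steinberg up to twist at $P_0$.

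\begin{proposition}\label{prop:dense}
Every eigensystem occurring in $\Pi$ is a limit of $\cX_{\rm St}$.
\end{proposition}

We need two estimates. The group $G^1=I^{\rm der}(F_P)$ is the unitary group of a semisimple $\Q_\ell$-algebra $\mathcal A$ with involution. Let $d$ be its dimension over $\Q_\ell$. For an order $\mathfrak o\subset\mathcal A$ stable under the involution and a large integer $a$, put $U_m=G^1\cap(1+\ell^{a+m}\mathfrak o)$ and $U=U_0$. Then $U$ is uniform and $U_m=U^{\ell^m}$. For a compact group $J$ write $\Lambda(J)=\cO[[J]][1/\ell]$. The ring $\Lambda(U)$ is a Noetherian domain, and $\rk_U$ denotes rank over it.

Fix one weight $W_0$ above $P$ with central character $z^\kappa$. Let
$$W_D=\bigoplus_V V^{\oplus\dim V},$$
where $V$ runs over the irreducible algebraic representations of the adjoint group of $G^1$, with highest weight of norm at most $D$, such that all constituents of $W_0\otimes V$ are very regular. The last condition only excludes weights within a bounded distance of finitely many hyperplanes. So Weyl's dimension formula gives $\dim W_D\gg D^d$.

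\begin{lemma}\label{lem:ker}
For $0\ne\alpha\in\Lambda(U)$, the kernel of $\alpha$ on $W_D$ has dimension $O(D^{d-1})$.
\end{lemma}
\begin{proof}
Matrix coefficients embed $W_D$ into the functions on $U$ given by polynomials of degree $O(D)$ on $\mathcal A$. Parametrize $U$ by $g=(1+X/2)(1-X/2)^{-1}$, with $X$ in the lattice of skew elements of $\ell^a\mathfrak o$. Identify this lattice with $\Z_\ell^d$; the cosets of $U_m$ are then the classes modulo $\ell^m$.

A function in $W_D$ has the form $Q(X)/\Delta(X)^j$, with $Q$ a polynomial of degree at most $CD$ for a constant $C$, and $\Delta(X)=\det(1-X/2\,|\,\mathcal A)\equiv1\bmod\ell$. Let $m$ be minimal with $\ell^m>CD$. If the function is $\cO$-valued, so is $Q$. Then $Q$ is an integral combination of products of binomial coefficients $\binom{X_i}{j_i}$ with $j_i<\ell^m$. Modulo $\ell$ these depend only on $X\bmod\ell^m$. So the reduction of the unit ball of $W_D$ embeds into $k[U/U_m]$.

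Scale $\alpha$ to have nonzero reduction $\bar\alpha\in k[[U]]$. The dimension to be bounded is at most that of the kernel, or equivalently the cokernel, of $\bar\alpha$ on $k[U/U_m]$. The graded ring of $k[[U]]$ is $k[b_1,\dots,b_d]$. So the cokernel has dimension at most
$$\dim k[b_1,\dots,b_d]/(\mathrm{gr}\,\bar\alpha,b_1^{\ell^m},\dots,b_d^{\ell^m})=O(\ell^{m(d-1)}).\qedhere$$
\end{proof}

\begin{lemma}\label{lem:rank}
Let $J$ be the image in the adjoint group of a compact open subgroup of $G^1$, and choose $U$ as above normal in $J$. For a finitely generated $\Lambda(J)$-module $M$,
$$\lim_{D\to\infty}\frac{\dim\Hom_{\Lambda(J)}(M,W_D)}{\dim W_D}=\frac{\rk_UM}{[J:U]}.$$
\end{lemma}
\begin{proof}
If $\rk_UM=0$, then $M$ is a quotient of a finite sum of modules $\Lambda(U)/\Lambda(U)\alpha$, and Lemma \ref{lem:ker} applies.

A finite normal subgroup of $J$ centralizes an open subgroup, so it is trivial. Hence $k[[J]]$ is a prime ring \cite[Thm.~A]{AB}, and so is $\Lambda(J)$. Inverting the nonzero elements of $\Lambda(U)$ therefore gives a simple Artinian ring. Over it, $M^{[J:U]}$ and $\Lambda(J)^{\rk_UM}$ become isomorphic, having equal ranks. Clearing denominators gives maps between these two $\Lambda(J)$-modules in both directions, with cokernels of rank $0$. The general case follows.
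\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Let $\widehat\T$ be the inverse limit of the images of $\T$ acting on the finite modules $(\Pi^\circ/\ell^m)^{U_m}$. It is compact, acts faithfully on $\Pi$, and commutes with $I(F_P)$. Eigensystems in $\Pi$, including those in $\cX_{\rm St}$, extend continuously to it. It suffices to show that $\widehat\T\to\T_{\cX_{\rm St}}$ is injective, as it is then a homeomorphism. Suppose that $t\neq0$ lies in the kernel.

Let $\mathfrak f$ run over the faces of a chamber in the building of $I^{\rm der}(F_{P_0})$. Let $J_{\mathfrak f}\subset G^1$ be the product of the stabilizer of $\mathfrak f$ and a fixed small open subgroup at $P\setminus P_0$. For an irreducible unitary representation $\tau$ of $I^{\rm der}(F_{P_0})$, the alternating sum of the dimensions of its invariants under these stabilizers is the Euler characteristic of its continuous cohomology. It vanishes unless every local factor of $\tau$ is trivial or Steinberg \cite[XI.3.9]{BW}. In an automorphic representation of regular weight no factor is trivial, by strong approximation; the local groups are isotropic because $n\ge2$. Since $t$ acts by a scalar on each automorphic representation and kills those in $\cX_{\rm St}$,
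\begin{equation}\label{eq:EP}
\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\,\mathrm{rank}\big(t\,|\,(\Pi\otimes W_0\otimes W_D)^{J_{\mathfrak f}}\big)=0 .
\end{equation}

Let $M$ be the continuous dual of $\Pi\otimes W_0$. By \eqref{eq:par}, $J_{\mathfrak f}$ acts on it through its image in the adjoint group. Arithmetic subgroups of $I^{\rm ad}(F)$ are finite. So $U$ acts freely, with finitely many orbits, on $I(F)Z(\A_F^\infty)\backslash I(\A_F^\infty)/K^P$, and $M$ is finite free over $\Lambda(U)$. Thus $c=\vol(U)\rk_U(tM)$ is positive, and it is independent of $U$.

The space in \eqref{eq:EP} is $\Hom_{\Lambda(J_{\mathfrak f})}(M,W_D)$, and the kernel of $t$ on it is $\Hom_{\Lambda(J_{\mathfrak f})}(M/tM,W_D)$. Divide by $\dim W_D$ and apply Lemma \ref{lem:rank}. We get
$c\sum_{\mathfrak f}(-1)^{\dim\mathfrak f}\vol(J_{\mathfrak f})^{-1}=0$.
This contradicts the nonvanishing of the Euler--Poincar\'e measure \cite[\S3]{Ser}.
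\end{proof}

\section{Steinberg forms at bad primes}\label{s:St}

Let $h\in\cO[H]^H$ be the function $\prod_{i,j}(\alpha_i+\alpha_j)$ of the eigenvalues $\alpha_i$ in the spin representation. Note that $h(1)\ne0$.

\begin{proposition}\label{prop:generic}
Let $\pi$ be a Steinberg form and $v$ a finite place.
\begin{enumerate}
\item For $\sigma\in W_v$, the class of $\iota^{-1}\rho^W_{\pi,\iota,v}(\sigma)_\sss$ is independent of $\ell$ and $\iota$.
\item Suppose that $F\ne\Q$, that (St) holds at a place other than $v$, and that $\pi_v$ is in the principal series. If $h(\phi_{\pi_v}(\sigma))\neq0$, this class is that of $\phi_{\pi_v}(\sigma)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) For $\std$ and $\cN$ use (A1). Let $F'/F$ be as in (K3), and let $F''$ be the fixed field of a decomposition group at $v$. Then $F'/F''$ is solvable, so $\spin\circ\rho_\pi$ is automorphic over $F''$ by \cite[Lem.~2.2.2]{BLGGT}. One completion of $F''$ is $F_v$, so (A1) applies to $\spin$ as well.

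(2) By (1) we may take $v\nmid\ell$. After a twist we are in the setting of (K2), and by Lemma \ref{lem:transfer} we can arrange $\pi^\natural_v\simeq\pi_v$. The Hodge cocharacter of the Shimura datum is nontrivial at only one embedding of $F$. So $r_{-\mu}$ in (Ig) is $\spin^\vee$ on the factor at $v$, and is trivial on the other factors above $p$. Fargues--Scholze parameters are compatible with products, parabolic induction and class field theory \cite[Thm.~I.9.6]{FS}. Hence (K2) and (Ig) show that every eigenvalue of $\spin\rho_\pi(\sigma)$ is an eigenvalue of $\spin\phi_{\pi_v}(\sigma)$.

By (A2) and (K1), $\rho_\pi(\sigma)_\sss$ is conjugate to $\pm\phi_{\pi_v}(\sigma)$. The minus sign would force $h(\phi_{\pi_v}(\sigma))=0$.
\end{proof}

\section{Local-global compatibility for definite groups}\label{s:def}

Let $I$ be definite, and let $\omega$ be as in \S\ref{s:dense}, satisfying \eqref{eq:par} for some $P_0$. An \emph{$\ell$-adic form} is an irreducible smooth representation $\tau$ of $I(\A_F^{\infty,\ell})$, with Hecke eigenvalues in a finite extension of $\Q_\ell$, that embeds into the continuous functions $I(F)\backslash I(\A_F^\infty)\to\C_\ell$ with central character $\hat\omega$. The prime-to-$\ell$ part of a cohomological automorphic representation with central character $\omega$ is an example.

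\begin{lemma}\label{lem:exist}
An $\ell$-adic form $\tau$ has a semisimple representation $\rho_\tau\colon\Gamma_F\to H(\lql)$, odd and compatible with $\tau$ at almost all places.
\end{lemma}
\begin{proof}
Let $P$ consist of all places above $\ell$. Let $\T$ be generated by the $T_{v,f}$ for $v$ outside a large finite set. The eigensystem of $\tau$ occurs in $\Pi$, as one sees by applying a continuous $L$-linear form on $\C_\ell$. The members of $\cX_{\rm St}$ transfer to Steinberg forms by Lemma \ref{lem:transfer}, with bad primes in a fixed finite set. Now apply (K1) and Propositions \ref{prop:dense} and \ref{prop:limit}. Oddness follows from $(\Tr\std)_c=(-1)^n$.
\end{proof}

\begin{theorem}\label{thm:lp}
Let $I$ be definite and split at all finite places, and let $\pi$ be a cohomological automorphic representation of $I(\A_F)$. Let $v\ne v'$ be places above $\ell$, with $\pi_v$ in the principal series and $\omega_{\pi,v'}(-1)=1$. Then $\rho_\pi$ is compatible with $\pi$ at $v$.
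\end{theorem}
\begin{proof}
All forms below have central character $\omega_\pi$. Their Galois representations exist by Lemma \ref{lem:exist} with $P_0=\{v'\}$, and are de Rham by Lemma \ref{lem:dR}. Let $r$ be $\spin$ or $\std$. We must show that $\WD_v(r\circ\rho_\pi)^\sss\simeq r\circ\phi_{\pi_v}$.

\smallskip\noindent\textbf{The finite slope family.} The Jacquet module of $\pi_v$ for a Borel subgroup is nonzero. So $\pi$ gives a point $x_0$ on the eigenvariety of forms of finite slope at $v$, with fixed central character and fixed weight at the other places above $\ell$ \cite{Em,Loe}. Let $\hat T\subset H$ be the dual torus. The construction provides an irreducible reduced affinoid $X\ni x_0$, finite and surjective over a polydisc in weight space, and a continuous homomorphism $\delta\colon F_v^\times\to\hat T(\cO(X))$. A point $x$ whose weight differs from that of $x_0$ by a sufficiently dominant algebraic character comes from an automorphic representation $\pi_x$, with $\pi_{x,v}$ in the principal series. At these points and at $x_0$,
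\begin{equation}\label{eq:delta}
\delta_x(a)=\phi_x(a)\prod_{y\colon F_v\to\lql}\mu_{x,y}(y(a))^{-1},
\end{equation}
where $\phi_x$ is a $\hat T$-valued representative of $\phi_{\pi_{x,v}}$, and $\mu_{x,y}$ is the Hodge--Tate cocharacter of $\rho_x:=\rho_{\pi_x}$ in a fixed Weyl chamber.

The weights of $r$ have multiplicity one. Order them lexicographically as $\lambda_1,\dots,\lambda_m$, compatibly with this chamber. For a constant $C$, let $X_C$ be the set of classical points as above that have very regular weight above $v$ and satisfy $\langle\lambda_{i+1}-\lambda_i,\mu_{x,y}\rangle>C$ for all $i$ and $y$, for both choices of $r$. It is Zariski dense in $X$. The valuations of the units $\lambda_i\delta(\varpi_v)$ are bounded on $X$. So \eqref{eq:delta} gives
\begin{equation}\label{eq:slope}
\mathrm{val}\,\lambda_i\phi_x(\varpi_v)=\mathrm{val}(\varpi_v)\sum_y\langle\lambda_i,\mu_{x,y}\rangle+O(1).
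\end{equation}
Take $C$ large. Then for $x\in X_C$ and $\deg\sigma>0$, the eigenvalues of $r\phi_x(\sigma)$ have distinct valuations. In particular $h(\phi_x(\sigma))\neq0$.

\smallskip\noindent\textbf{The family of fixed weight.} We prove the theorem for $x\in X_C$. Fix $\sigma\in W_v$ of positive degree. Apply Proposition \ref{prop:dense} with $P$ the set of places above $\ell$ other than $v$, with $P_0=\{v'\}$, and with the weight and level of $\pi_x$ outside $P$. Include in $\T$ suitable $\ell$-power multiples of $z_{\sigma,h}$ and $z_{\sigma,\Tr r}$. By Lemmas \ref{lem:transfer} and \ref{lem:shrink}, $\pi_x$ is a limit of Steinberg forms $\pi'$ such that $\pi'_v$ is in the principal series and $h(\phi_{\pi'_v}(\sigma))\neq0$.

The level at $v$ is fixed, so all $\phi_{\pi'_v}$ are trivial on one open subgroup $I_0\subset I_v$, normal in $W_v$. Define $K/F_v$ by $W_K=\langle\sigma\rangle I_0$. Proposition \ref{prop:generic}(2) applies to $\sigma$ and to every element of $I_0$. Hence $r\circ\rho_{\pi'}|_{\Gamma_K}$ is semistable, with Hodge--Tate weights independent of $\pi'$, and the trace of $\sigma$ on its Weil--Deligne representation is the eigenvalue of $z_{\sigma,\Tr r}$. Proposition \ref{prop:st} gives the same trace identity for $\pi_x$. As $\sigma$ was arbitrary, $\WD_v(r\circ\rho_x)^\sss\simeq\oplus_i\lambda_i\phi_x$.

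\smallskip\noindent\textbf{Specialization to $x_0$.} Let $x\in X_C$. By \eqref{eq:slope}, the monodromy of $\WD_v(r\circ\rho_x)$ vanishes and its characters are distinct. Consider the submodule of the associated filtered module spanned by the first $i$ characters. Its Newton number exceeds the least possible Hodge number of a rank $i$ submodule by $O(1)$. The gaps between Hodge--Tate weights exceed $C$. So weak admissibility forces this submodule to carry the $i$ smallest weights at each embedding. Therefore $r\circ\rho_x|_{\Gamma_{F_v}}$ is trianguline with parameters $\lambda_1\delta_x,\dots,\lambda_m\delta_x$. It is strictly trianguline, since the $\lambda_i\phi_x$ are distinct.

The traces of the $r\circ\rho_x$ interpolate to a pseudocharacter on $X$ (cf.\ \cite[\S7.5]{BC}). After a finite cover and a blow-up, it is the trace of a locally free, generically semisimple family \cite[Lem.~7.8.11]{BC}. By \cite[Thm.~6.3.13]{KPX}, a family that is strictly trianguline on a Zariski dense set, with parameters given by global characters, is trianguline at every point, with those parameters up to algebraic characters. Algebraic characters become trivial when Fontaine's element $t$ is inverted in the Robba ring. So by \eqref{eq:delta} the Jordan--H\"older factors of $D_{\rm rig}(r\circ\rho_\pi|_{\Gamma_{F_v}})[1/t]$ are given by the smooth characters $\lambda_i\phi_{x_0}$. Since $\rho_\pi$ is de Rham, these are the constituents of $\WD_v(r\circ\rho_\pi)$.
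\end{proof}

\begin{corollary}\label{cor:away}
Let $\tau$ be an $\ell$-adic form. Then $\rho_\tau$ is compatible with $\tau$ at every $v\nmid\ell$ where $\tau_v$ is in the principal series.
\end{corollary}
\begin{proof}
First let $\pi$ be a Steinberg form with (St) away from $v$ and with $\pi_v$ in the principal series. Let $p$ be the prime below $v$. Choose a totally real quadratic extension in which $v$ splits as $ww'$. Choose a second one on top of it, split at $w$ and not at $w'$. By Lemma \ref{lem:transfer}, $\pi$ has a base change to a definite group over this field, split at all finite places, with component $\pi_v$ above $w$. Its central character is composed with the norm, so it is trivial on $-1$ above $w'$. Theorem \ref{thm:lp} shows that the $p$-adic representations of $\pi$ are compatible with $\pi$ at $v$. By Proposition \ref{prop:generic}(1), so are the $\ell$-adic ones.

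Now repeat the proof of Lemma \ref{lem:exist}, adding to $\T$ integral multiples of $z_{\sigma,f}$ and $z_{\sigma,1}$, for given $\sigma\in W_v$ and $f$. We have just shown that $z_{\sigma,1}f_\sigma=z_{\sigma,f}$ at every member of $\cX_{\rm St}$. So this identity holds at $\tau$.
\end{proof}

\section{The split group at an auxiliary prime}\label{s:aux}

Let $\pi$ be as in Theorem \ref{thm:A}, so that $\omega_{\pi,y}(z)=z^{-\kappa}$ for an integer $\kappa$ independent of $y$ \cite[Lem.~7.1]{KS}. In this section $\ell$ is odd and split completely in $F$, and $\pi$ is unramified above $\ell$.

Let $A_0=E_0\otimes_\Z\cO_F^n$, for a supersingular elliptic curve $E_0$ over $\overline{\mathbb F}_\ell$, with its natural prime-to-$\ell$ polarization $\lambda_0$. Let $I$ be the group of $F$-linear self-quasi-isogenies of $A_0$ that preserve $F^\times\lambda_0$. It is a definite inner form of $\GSp_{2n}$. A symplectic basis $\eta_0$ of the prime-to-$\ell$ Tate module identifies $I(\A_F^{\infty,\ell})$ with $\GSp_{2n}(\A_F^{\infty,\ell})$.

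\begin{lemma}\label{lem:hol}
Let $\tau$ be a cuspidal representation of $\GSp_{2n}(\A_F)$ generated by a holomorphic form of even parallel scalar weight $m$. Suppose that $\omega_\tau$ has finite order and is trivial at infinity, and that $\omega_{\tau,v}(-1)$ is the same for all $v|\ell$. Then some representation $\Gamma_F\to H(\lql)$ is compatible with $\tau$ at all $v\nmid\ell$ where $\tau_v$ is in the principal series.
\end{lemma}
\begin{proof}
After twisting $\tau$ by an integral power of $|\simil|$, its holomorphic vectors are Hilbert--Siegel modular forms $f$ in the geometric sense. Thus $f$ assigns an element of $(\det\mathrm{Lie}\,A)^{-m}$ to an abelian variety $A$ with $F$-action, an $F^\times$-class of polarizations and a full level structure. It is functorial in quasi-isogenies.

Lift $A_0$, with its $\cO_F$-action and polarization, to the integers of a finite extension of $W(\overline{\mathbb F}_\ell)[1/\ell]$. Let $\mathcal G$ be the $\ell$-divisible group of the lift. Fix a symplectic basis $\eta_\ell$ of its rational Tate module and a basis of $\det\mathrm{Lie}\,\mathcal G$.

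An element $j\in I(F_\ell)$ is a quasi-isogeny from the special fiber of $\mathcal G$ to $A_0[\ell^\infty]$. By Serre--Tate theory it defines a formal abelian scheme $A_j$ with $A_j[\ell^\infty]=\mathcal G$, together with an $\ell$-power quasi-isogeny from its special fiber to $A_0$. Since $j$ scales $\lambda_0$ by an element of $F_\ell^\times$, a multiple of $\lambda_0$ lifts to $A_j$, which is therefore algebraic. Put
$$\varphi_f(j,g)=f\big(A_j,F^\times\lambda_0,(\eta_\ell,\eta_0g)\big)\in\C_\ell,\qquad g\in I(\A_F^{\infty,\ell}).$$
An element $\gamma\in I(F)$ lifts to a quasi-isogeny $A_j\to A_{\gamma j}$ that is the identity on $\mathcal G$. So $\varphi_f$ is left $I(F)$-invariant. It is continuous, because $I(F_\ell)$ acts continuously on the Rapoport--Zink spaces of finite level \cite{Far}. The map $f\mapsto\varphi_f$ is equivariant away from $\ell$. By weak approximation, $\varphi_f$ has central character $\hat\omega_\tau$.

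The lifts of $A_0$ with level structure fill an analytic open subset of the moduli space, and this subset meets every component as $\eta_\ell$ and $g$ vary. So $\varphi_f\ne0$ for a suitable choice of $\mathcal G$ and $\eta_\ell$.

If $\omega_{\tau,v}(-1)=1$ for $v|\ell$, apply Corollary \ref{cor:away}, with $P_0$ the set of all places above $\ell$. Otherwise let $\langle\varepsilon\rangle$ be the pro-$\ell$ part of the cyclotomic character, and multiply $\varphi_f$ by $\langle\varepsilon\rangle^{1/2}\circ\simil$. This multiplies $\omega_\tau$ by $|\cdot|$ and by the inverse Teichm\"uller character, which changes the sign at every $v|\ell$. Apply Corollary \ref{cor:away} and twist back.
\end{proof}

\begin{proposition}\label{prop:aux}
For $\ell$ as in this section, there is a semisimple $\rho\colon\Gamma_F\to H(\lql)$ compatible with $\pi$ at all $v\nmid\ell$ where $\pi_v$ is in the principal series.
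\end{proposition}
\begin{proof}
Let $E/F$ be a CM quadratic extension, with conjugation $c$. Put
$$\tilde G=(\GSp_{2n}\times\mathrm{Res}_{E/F}\Gm)/\Gm,\qquad G_E=\{(g,z)\in\tilde G:\simil(g)zz^c=1\}.$$
The action on $F^{2n}\otimes_FE$ embeds $\mathrm{Res}_{F/\Q}G_E$ into a symplectic group over $\Q$. This makes its symmetric space of Hodge type in the sense of \cite[\S4]{Sch}. For a place $w$ of $E$ split over $v$, identify $\GSp_{2n}(F_v)$ with $G_E(F_v)$ by taking $z_w=\simil(g)^{-1}$ and $z_{w^c}=1$.

Extend $\omega_\pi$ to an algebraic Hecke character $\theta$ of $E$. Restricting the forms in $\pi\boxtimes\theta$ to $G_E$ gives a cohomological cuspidal representation $\pi_E$, whose component at a split $w$ is $\pi_v\otimes(\theta_w\circ\simil)^{-1}$. Fix a small level away from $\ell$ at which $\pi_E$ occurs. Fix a split $w_0\nmid\ell$, an element $\sigma\in W_{w_0}$, and $f_0\in\cO[H]^H$. Let $\T$ be generated by the $T_{w,f}$ at almost all split $w$, and by integral multiples of $z_{\sigma,f_0}$ and $z_{\sigma,1}$. Let $\cX$ be the set of eigensystems of cuspidal sections of powers of the Hodge line bundle, of any level at $\ell$.

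We claim that the eigensystem $x$ of $\pi_E$ is a limit of $\cX$. Give $\T$ the topology defined by $\cX$. By \cite[Thm.~4.3.1]{Sch}, every class in the completed compactly supported cohomology modulo $\ell^m$ is killed by an open ideal. Now $x$ occurs in $H^*_c$ of an $\cO$-local system at finite level. By the Hochschild--Serre spectral sequence, this cohomology modulo $\ell^m$ is killed by the $s$-th power of an open ideal, where $s$ is independent of $m$. So $x$ is continuous. By Lemma \ref{lem:shrink} we keep only the members of $\cX$ congruent to $x$.

Let $\tau_E$ be a holomorphic cuspidal representation giving such a member. Its central character is trivial at infinity; extend it to a Hecke character $\theta'$ of $E$ of finite order. The subgroup $\tilde G(F)\A_E^\times G_E(\A_F)$ of $\tilde G(\A_F)$ is open, of index at most $2$. By Hasse's norm theorem the forms in $\tau_E$ extend to it with central character $\theta'$, and we extend them further by zero. This gives a cuspidal representation $\tau$ of $\GSp_{2n}(\A_F)$, holomorphic of even parallel weight, with $\omega_\tau=\theta'|_{\A_F^\times}$ and $\tau_{E,w}=\tau_v\otimes(\theta'_w\circ\simil)^{-1}$ at split places.

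The congruence with $x$, applied to central Hecke operators, gives $(\hat\theta'/\hat\theta)(a/a^c)\equiv1$ for all finite ideles $a$ of $E$. For $v|\ell$ take $a\in E_v^\times$ with $a^c=-a$. As $\ell$ is odd and $\pi_v$ is unramified, $\omega_{\tau,v}(-1)=\hat\omega_{\pi,v}(-1)=(-1)^\kappa$. So Lemma \ref{lem:hol} applies to $\tau$. Restricting to $\Gamma_E$ and twisting by $\hat\theta'^{-1}$, we get a representation compatible with $\tau_E$ at all split principal series places prime to $\ell$.

Proposition \ref{prop:limit} now gives a representation attached to $x$. The identity $z_{\sigma,1}(f_0)_\sigma=z_{\sigma,f_0}$ holds on $\cX$, hence at $x$. Up to local conjugacy the representation does not depend on $w_0$, $\sigma$ or $f_0$. Its twist $\rho_E$ by $\hat\theta$ is therefore compatible with $\pi$ at every principal series place $v\nmid\ell$ that splits in $E$. Apply Proposition \ref{prop:descent} to $R_\pi$ and the $\rho_E$. Every $v$ splits in some $E$, so the proposition follows.
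\end{proof}

\section{Base change and the proof of the main theorem}\label{s:bc}

Let $\psi=\boxplus\tau_i[d_i]$ be the parameter of $\pi$. Say that $\psi$ is \emph{unipotent} over a totally real extension of $F$ if each $\tau_i$ has a cuspidal base change to it, compatible at all places, whose local parameters at finite places are trivial on inertia. Call $F'$ \emph{admissible} if it is biquadratic over a field $F''\supset F$, if $\psi$ is unipotent over $F''$ and $F'$, and if the places of $F''$ where the base change of some $\tau_i$ ramifies split completely in $F'$.

\begin{lemma}\label{lem:fields}
\begin{enumerate}
\item Every finite extension of $F$ is linearly disjoint from some admissible Galois extension.
\item If $\sigma\in W_v$ has positive degree, some admissible $F'$ has distinct places $w,w'$ above $v$ with $\sigma\in W_w$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Thm.~1.7]{PT}, each $\tau_i$ has an irreducible Galois representation at some prime. Let $\tilde F/F$ be totally real, solvable and Galois, and disjoint from the component fields of these representations. They stay irreducible over $\tilde F$. So by \cite[Lem.~2.2.2]{BLGGT} and (A1), the $\tau_i$ have cuspidal base changes to all intermediate fields. By \cite[Lem.~4.1.2]{CHT} we can prescribe the completions of $\tilde F$ at finitely many places, and keep it disjoint from any given finite extension.

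For (1), choose $F''$ in this way so as to kill inertia, and compose it with a suitable biquadratic extension of $F$.

For (2), choose $\tilde F$ whose completion at $v$ kills inertia in all the $\tau_{i,v}$. Enlarging this completion by an unramified extension, we can arrange that the cyclic group generated by $\sigma$ in its Galois group meets inertia trivially. Replace $F$ by the fixed field of this cyclic group, and $v$ by the corresponding place. Then $\sigma$ still lies in $W_v$, and the parameters at $v$ are trivial on inertia. Now carry out (1) with $v$ split completely.
\end{proof}

\begin{proposition}\label{prop:bc}
Let $F'$ be admissible, and $I$ the definite inner form over $F'$ split at all finite places. There is a cohomological automorphic representation $\pi'$ of $I(\A_{F'})$ which is the base change of $\pi$ almost everywhere, and whose finite components are twists of Iwahori-spherical representations.
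\end{proposition}
\begin{proof}
The group $I$ exists because $[F':\Q]$ is even. The base change $\psi'$ of $\psi$ is a discrete parameter: its constituents remain distinct and of the same type, as one sees at a real place.

Apply the multiplicity formula \cite{Ta19} to $I^{\rm der}$, with the rigid inner twist and the Whittaker datum normalized in the same way at all real places. At finite places take the members given by (A3). At a real place the packet consists of the finite-dimensional representation $\xi_y^\vee$. Its character has order dividing $4$, and is the same at the four places above a real place of $F''$. So the product of the local characters is trivial.

Arthur's character $\epsilon_{\psi'}$ is a product of symplectic Rankin--Selberg root numbers. Their local factors are signs, equal to $1$ at unramified places. The other places come in groups of four with equal factors. So $\epsilon_{\psi'}=1$, and our representation is automorphic.

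By \cite{LS} it occurs in an automorphic representation $\pi''$ of $I(\A_{F'})$, whose finite components are then twists of Iwahori-spherical ones. At each real place $\pi''$ differs from $\xi_y^\vee$ by some $|\simil|^{s_y}$. The Hecke character $\omega_{\pi''}/(\omega_\pi\circ N_{F'/F})$ has exponents $2s_y$. By Weil's criterion one with exponents $s_y$ also exists. After twisting by it, $\pi''$ has weight $\xi$.

Let $\ell$ and $\rho$ be as in Proposition \ref{prop:aux}. We have $\omega_{\pi'',w}(-1)=1$ at all finite $w$, so Lemma \ref{lem:exist} gives $\rho_{\pi''}$. Both $\rho_{\pi''}$ and $\rho|_{\Gamma_{F'}}$ lift $R_\pi|_{\Gamma_{F'}}$. By \cite[Prop.~B.1]{KS}, $\rho|_{\Gamma_{F'}}$ is conjugate to $\rho_{\pi''}\otimes\chi$ for a character $\chi$. Comparing spinor norms shows that $\chi$ has finite order. Take $\pi'=\pi''\otimes(\chi\circ\simil)$.
\end{proof}

\begin{theorem}\label{thm:final}
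All assertions of Theorem \ref{thm:A} hold.
\end{theorem}
\begin{proof}
For each admissible $F'$ fix a $\pi'$ as in Proposition \ref{prop:bc}. Now let $\ell$ and $\iota$ be arbitrary. Lemma \ref{lem:exist} gives $\rho_{\pi',\iota}$. Lemma \ref{lem:fields}(1) and Proposition \ref{prop:descent} give $\rho_{\pi,\iota}$ with $\rho_{\pi,\iota}|_{\Gamma_{F'}}\approx\rho_{\pi',\iota}$ for all admissible $F'$.

The first two claims of (i) hold over every admissible $F'$. They hold over $F$, since $F'$ may be chosen disjoint from any given component field. For the same reason, when $\ell$ is as in \S\ref{s:aux}, $\rho_{\pi,\iota}$ is locally conjugate to the representation of Proposition \ref{prop:aux}. Oddness can be tested over $F'$. Part (ii) is Lemma \ref{lem:dR}.

Let $\sigma\in W_v$ have positive degree, and choose $F',w,w'$ by Lemma \ref{lem:fields}(2). Apply Corollary \ref{cor:away} if $v\nmid\ell$, and Theorem \ref{thm:lp} if $v|\ell$. In both cases
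$$\iota^{-1}\rho^W_{\pi,\iota,v}(\sigma)_\sss\ \text{ is conjugate to }\ \phi_{\pi'_w}(\sigma).$$
The right side does not involve $\ell$ or $\iota$. This proves the first claim of (iii). Under (gen), $\WD_v(R_\pi)$ is pure by (A1). Hence so is $\WD_v(r\circ\rho_{\pi,\iota})$ for irreducible $r$. A pure Frobenius-semisimple Weil--Deligne representation is determined by its semisimplification \cite[Lem.~1.4]{TY}. This completes (iii).

By (iii), it suffices to prove (iv) for one $\ell$. Take $\ell$ as in \S\ref{s:aux} and prime to $v$, and use Proposition \ref{prop:aux}. Uniqueness follows from (iv) and Chebotarev's theorem.

If $\pi_v$ is Iwahori-spherical, (iv) shows that $\rho^W_{\pi,\iota,v}$ is trivial on inertia. This is semistability. If $\pi_v$ is unramified, the monodromy operator vanishes in $\std$ by (A1) and (A2), so it vanishes.

Finally, assume (gen) and let $\pi_v$ be Iwahori-spherical. Then $\pi_v^L$ is essentially tempered. Its Kazhdan--Lusztig parameter \cite{KL} and the parameter coming from $\rho_{\pi,\iota}$ have the same Frobenius class $s$, by (iv). Each has the form $s=s_0\,u(\mathrm{diag}(q_v^{-1/2},q_v^{1/2}))$, where $u\colon\mathrm{SL}_2\to H$ gives the monodromy and $s_0$ is compact modulo center and commutes with $u$. The polar decomposition of $s$ determines $s_0$ and the restriction of $u$ to the diagonal torus. By the conjugacy theorem for $\mathfrak{sl}_2$-triples, the two maps $u$ are then conjugate by an element centralizing $s$. This proves (v).
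\end{proof}

\section{Functional equation of the spin $L$-function}

\begin{corollary}\label{cor:L}
The assertions of Theorem \ref{thm:B} hold.
\end{corollary}
\begin{proof}
Since $\pi$ is cohomological, the characteristic polynomials of Frobenius in $\spin\circ\phi_{\pi_v}$ have coefficients in one number field. By Theorem \ref{thm:A}(ii), (iv) and (v), the $\spin\circ\rho_{\pi,\iota}$ form a weakly compatible system in the sense of \cite{PT}; crystallinity is part of that definition. The system is regular by assumption, and pure by (gen).

By \cite[Lem.~0.1]{KS} it is symplectic if $n(n+1)/2$ is odd and orthogonal otherwise, with multiplier $\cN\circ\rho_{\pi,\iota}$. By (i) this multiplier takes the value $(-1)^{n(n+1)/2}$ on complex conjugations. So the system is totally odd and polarized. Patrikis and Taylor \cite[Cor.~2.2]{PT} prove that the completed $L$-function of a pure, regular, totally odd, polarized weakly compatible system is meromorphic and satisfies its functional equation.
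\end{proof}

\end{document}
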